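\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathcal D}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dist}{dist}

\title[Lipschitz estimates in double phase homogenization]{Uniform Lipschitz estimates in the homogenization\\ of degenerate and double phase functionals}
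\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lipschitz estimates, independent of $\eps$, for bounded minimizers of a general class of convex functionals
$$w\mapsto\int F(x/\eps,Dw)\,dx$$
with degenerate ellipticity and non-standard growth. The model is Zhikov's double phase integrand $F(x,z)=b(x)(|z|^p+a(x)|z|^q)$. For periodic, merely measurable coefficients, the estimate holds down to the scale $\eps$ for all $1<p\le q<\infty$. There is no bound on the gap $q/p$, and the Lavrentiev phenomenon is allowed. For random coefficients generated by independent variables, it holds above a random scale with stretched exponential tail, when $q=p$ or $q<(n+p)/2$. In particular, the Lipschitz estimates of Avellaneda \& Lin and of Armstrong \& Smart extend to the $p$-Laplacian in such media, for every $p>1$. The proof needs no gradient continuity for the homogenized problem.
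\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

This paper develops a regularity theory for double phase integrals in the setting for which they were devised, that of rapidly oscillating coefficients. The model is
\begin{equation}\label{model}
\mathcal P_\eps(w,\Omega):=\int_\Omega b(x/\eps)\big(|Dw|^p+a(x/\eps)|Dw|^q\big)\,dx\,,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, $w$ is scalar, and
\begin{equation}\label{coeff}
1<p\le q<\infty\,,\qquad 0\le a(\cdot)\le L\,,\qquad 1/L\le b(\cdot)\le L\,.
\end{equation}
Zhikov \cite{Z1,Z2,JKO} introduced such functionals to describe fine mixtures of two materials with different hardening exponents.

For $\eps=1$ the theory is well developed. By the work of Colombo \& Mingione \cite{CM1,CM2} and Baroni, Colombo \& Mingione \cite{BCM}, bounded minimizers have H\"older continuous gradient provided that
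\begin{equation}\label{gap}
a(\cdot),b(\cdot)\in C^{0,\alpha}\,,\quad \alpha\in(0,1]\,,\qquad\text{and}\qquad q\le p+\alpha\max\{1,p/n\}\,.
\end{equation}
Without a condition of this kind the Lavrentiev phenomenon may occur, and bounded minimizers may be discontinuous \cite{Z1,ELM,FMM}. We refer to \cite{HO,DM2} for extensions to much larger classes of integrands. The estimates in these papers depend on the modulus of continuity of the coefficients, so they are lost as $\eps\to0$. The nature of the problem also changes in the limit. If $a(\cdot)\not\equiv0$ is a periodic function of $x_n$ that vanishes on an interval, the homogenized integrand grows like $|z|^p+|(z_1,\dots,z_{n-1})|^q$. It is therefore anisotropic in the sense of the counterexamples of Giaquinta and Marcellini \cite{Gia,M}.

For linear periodic equations, Lipschitz estimates independent of $\eps$ are a theorem of Avellaneda \& Lin \cite{AL}. Moser \& Struwe \cite{MS} studied nonlinear periodic problems with quadratic growth. Armstrong \& Smart \cite{AS} proved the large-scale Lipschitz estimate for random, uniformly convex integrands with quadratic growth; see also \cite{AM,GNO}. The usual proofs borrow a $C^{1,\alpha}$-estimate from the homogenized equation. This route is obstructed already for the $p$-Laplacian, that is, when $a(\cdot)\equiv0$, since the homogenized operator is not known to inherit the ellipticity that such an estimate requires. For periodic equations of $p$-Laplacian type, large-scale H\"older estimates are in \cite{WXZ}. Koch \& Sch\"affner \cite{KSch} obtained large-scale $L^s$-estimates for the gradient with $s<\infty$, and Lipschitz estimates for non-degenerate equations. For non-degenerate random equations with $p$-growth see \cite{CG}. Under non-standard growth conditions, homogenization is understood qualitatively \cite{JKO,RS}, but we know of no uniform Lipschitz estimate.

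Our first result provides one. We write $Q_r(y):=y+(-r,r)^n$ and $Q_r:=Q_r(0)$, and periodic always means $\Z^n$-periodic. Minimality is understood in the full energy class.

\begin{definition}
A function $u\in W^{1,1}_{\loc}(\Omega)$ is a local minimizer for the integrand $F$ if $F(\cdot,Du)\in L^1_{\loc}(\Omega)$ and
$$\int_{\operatorname{supp}\varphi}F(x,Du)\,dx\le\int_{\operatorname{supp}\varphi}F(x,Du+D\varphi)\,dx$$
for every $\varphi\in W^{1,1}(\Omega)$ with compact support.
\end{definition}

\begin{theorem}[Double phase composites]\label{main1}
Let $a(\cdot),b(\cdot)$ be measurable and periodic, and assume \eqref{coeff}. Let $\eps\in(0,1/2]$, and let $u$ be a local minimizer of $\mathcal P_\eps$ in $Q_1$ with $\osc_{Q_1}u\le m$. Then
\begin{equation}\label{est1}
|u(x)-u(y)|\le c\,(|x-y|+\eps)\qquad\text{for a.e. }x,y\in Q_{1/2}\,,
\end{equation}
where $c\equiv c(n,p,q,L,m)$. If \eqref{gap} also holds, then
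\begin{equation}\label{est2}
\|Du\|_{L^\infty(Q_{1/2})}\le c\,,
\end{equation}
where $c$ depends in addition on $\alpha$, $[a]_{0,\alpha}$ and $[b]_{0,\alpha}$, but not on $\eps$.
\end{theorem}

No relation between $p$ and $q$ is needed in \eqref{est1}. Thus, for bounded minimizers in a periodic medium, gap conditions matter only below the period. There may be discontinuities in every cell, but their size is $O(\eps)$.

The double phase structure plays no role in \eqref{est1}. We consider Carath\'eodory integrands $F\colon\R^n\times\R^n\to[0,\infty)$ that are convex in the second variable, and set
$$\DD(x,z_1,z_2):=\frac{F(x,z_1)+F(x,z_2)}2-F\Big(x,\frac{z_1+z_2}2\Big)\ge0\,.$$
We call $F$ \emph{admissible} if
\begin{equation}\label{assF}
\left\{\begin{array}{c}
1/L\le F(x,z)\le L\ \text{ when }|z|=1\,,\qquad F(x,-z)\le LF(x,z)\\[5pt]
L^{-1}t^pF(x,z)\le F(x,tz)\le Lt^qF(x,z)\\[5pt]
F\big(x,\frac{z_1-z_2}2\big)\le\theta\,[F(x,z_1)+F(x,z_2)]+L\theta^{-\kappa}\,\DD(x,z_1,z_2)
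\end{array}\right.
\end{equation}
for all $x,z,z_1,z_2\in\R^n$, $t\ge1$ and $\theta\in(0,1]$. Here $1<p\le q$ and $L,\kappa\ge1$ are fixed, and we abbreviate $\data:=(n,p,q,L,\kappa)$.

The last line of \eqref{assF} is uniform convexity with a modulus of power type; differentiability is not required. It holds for $|z|^s$, $s\in[p,q]$, with $\kappa=2$. Indeed, in this case $\DD\gtrsim(|z_1|+|z_2|)^{s-2}|z_1-z_2|^2$, and there is nothing to prove unless $|z_1-z_2|\ge\theta(|z_1|+|z_2|)$. The condition is preserved by sums, by multiplication with non-negative functions of $x$, and by composition with linear maps. Hence the integrand in \eqref{model} is admissible, and so are
$$b(x)|z|^{p(x)}\,,\qquad \langle A(x)z,z\rangle^{p/2}\,,\qquad \sum_{i=1}^nb_i(x)|z_i|^{p_i(x)}\,.$$
Here the exponents are measurable with values in $[p,q]$, and the coefficients are measurable, bounded and uniformly positive.

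\begin{theorem}[Periodic media]\label{main2}
Let $F$ be admissible and periodic in $x$, and let $m\ge1$. If $u$ is a local minimizer in $Q_R$ and $\osc_{Q_R}u\le mR$, then
$$\osc_{Q_r}u\le c(\data,m)\,r\qquad\text{whenever }1\le r\le R\,.$$
\end{theorem}

We next replace periodicity by independence.

\begin{definition}\label{defrandom}
Let $\xi=(\xi_k)_{k\in\Z^n}$ be independent, identically distributed variables with values in a standard Borel space. A \emph{random medium} is a Borel map $(\xi,x,z)\mapsto F_\xi(x,z)$ with the following properties. Every $F_\xi$ is admissible with the same $\data$; $F_\xi(x+k,z)=F_{\xi_{\cdot+k}}(x,z)$ for $k\in\Z^n$; and $F_\xi(x,\cdot)$ depends only on those $\xi_k$ for which $x\in Q_1(k)$.
\end{definition}

An example is the random checkerboard, in which each unit cell is independently given the energy $|z|^p$ or $|z|^q$. The proportion of the two phases is arbitrary, and may be critical for percolation.

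\begin{theorem}[Random media]\label{main3}
Consider a random medium, and assume that
\begin{equation}\label{range}
q=p\qquad\text{or}\qquad q<\frac{n+p}2\,.
\end{equation}
There is $\beta\equiv\beta(\data)>0$ such that, for every $m\ge1$, one can find a random radius $X_m\ge1$ with
\begin{equation}\label{tail}
\PP(X_m>t)\le c(\data,m)\exp(-t^\beta)\qquad\text{for all }t>0
\end{equation}
and the following property. Almost surely, every local minimizer $u$ for $F_\xi$ in a cube $Q_R$, with $\osc_{Q_R}u\le mR$, satisfies
\begin{equation}\label{est3}
\osc_{Q_r}u\le c(\data)\,m^{q/p}\,r\qquad\text{whenever }X_m\le r\le R\,.
\end{equation}
\end{theorem}

For homogeneous integrands the estimates take their familiar linear form.

\begin{corollary}[The $p$-Laplacian]\label{main4}
Let $q=p>1$, and let $F$ be periodic and admissible, or a random medium. Assume that $F(x,tz)=t^pF(x,z)$ for $t>0$. Then every local minimizer $u\in W^{1,p}(Q_R)$ satisfies
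$$\fint_{Q_r}|Du|^p\,dx\le c(\data)\fint_{Q_R}|Du|^p\,dx\qquad\text{whenever }X\le r\le R\,.$$
Here $X=1$ in the periodic case. In the random case the estimate holds almost surely, and $\PP(X>t)\le c(\data)\exp(-t^\beta)$.
\end{corollary}

This applies to weak solutions of $\operatorname{div}(b(x)|Du|^{p-2}Du)=0$. As far as we know, for $p\ne2$ it is new in both the periodic and the random case.

\begin{remark}
The term $\eps$ in \eqref{est1} cannot be removed, by the discontinuous minimizers of \cite{Z1,ELM}. Boundedness cannot be dropped in Theorem \ref{main2}, since the integrand $|(z_1,\dots,z_{n-1})|^2+|z_n|^4$ is admissible and has unbounded minimizers for $n\geq 6$ \cite{Gia,M}. Some assumption on the medium is necessary already for linear equations \cite{Mey}. The results also fail for vector-valued minimizers, even without $x$-dependence \cite{SY}. On the other hand, we do not know whether \eqref{range} is necessary; it is used only in Lemma \ref{conc}. We make no attempt to optimize $\beta$.
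\end{remark}

\begin{remark}
In \cite{BCM} the bound $q\le p+\alpha$ is relaxed to $q<p+\alpha/(1-\gamma)$ for $C^{0,\gamma}$-regular minimizers, so that it disappears as $\gamma\to1$. It is conjectured there that this interpolation effect is a general feature of non-uniformly elliptic problems; see also \cite{DM1}. Our proof rests on an endpoint version of this effect. At any scale where the slopes of $u$ are bounded, the gap only affects constants, and we show that a bound on the slopes passes from each scale to the next.
\end{remark}

We close with a description of the proofs. Since the homogenized problem offers no excess decay, we show instead that the \emph{largest slope} of $u$ is almost monotone with respect to the scale.

The main step is Lemma \ref{halving}. Suppose that the difference quotients of step $2h$ in a direction $e$ are at most $M$. Then the set where those of step $h$ exceed $M$ is disjoint from its translate by $he$, and this yields a Poincar\'e inequality at scale $h$. Comparing $u$ with its translates yields a Caccioppoli inequality at a much larger scale. Together they show that the quotients of step $h$ are at most $M+\delta$, where $\delta$ is a power of the ratio of the scales. Translation by periods is used in \cite{MS}, and interpolation between a minimizer and its translates in \cite{KS}. The passage from $2h$ to $h$ may be seen as a variational counterpart of the two-point method of Ishii \& Lions \cite{IL}.

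In a random medium a translate of $u$ is no longer a minimizer. However, the argument only needs a function that is uniformly close to the translate and has almost the same local energy. We obtain it from a concentration inequality, applied simultaneously to all smooth boundary data (Section \ref{secrandom}).

Lemma \ref{halving} also requires some bound on the slopes at a scale well below $h$, but with an arbitrary constant. This comes from a compactness argument in the spirit of \cite{AL} (Sections \ref{secauto}--\ref{secblow}). In Section \ref{secprop} we alternate the two tools: compactness gains a few scales and spoils the constant, and Lemma \ref{halving} restores it. The remaining losses are summable, which gives the theorems.

\section{Notation and preliminaries}

The letter $c$ stands for a constant larger than one that may change from line to line. It depends on $\data$, and on further parameters where this is indicated. We write $B_r$ for the ball of radius $r$ centred at the origin, $|x|_1:=\sum_i|x_i|$, and $(f)_A:=\fint_Af\,dx$. Oscillations are essential ones. All cubes are open and have sides parallel to the axes. A \emph{lattice cube} is one with vertices in $\Z^n$. If $u$ is a local minimizer for $F$, then $u(y+r\,\cdot)/r$ is one for $F(y+r\,\cdot,\cdot)$, which is admissible with the same $\data$.

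Convexity and the first two lines of \eqref{assF} give $F(x,0)=0$ and
\begin{equation}\label{basic}
\begin{gathered}
|z|^p/c-1\le F(x,z)\le c(|z|+|z|^q)\,,\\
F(x,z_1+z_2)\le c[F(x,z_1)+F(x,z_2)]\,.
\end{gathered}
\end{equation}
Writing $z+y=(1-|y|)z+|y|(z+y/|y|)$ we obtain
\begin{equation}\label{lip}
F(x,z+y)\le F(x,z)+c|y|\,[1+F(x,z)]\qquad\text{for }|y|\le1\,.
\end{equation}
If $|z|\ge\theta$, with $\theta\in(0,1]$, then $F(x,z)\ge(|z|/\theta)F(x,\theta z/|z|)\ge L^{-2}\theta^{q-1}|z|$. Therefore, for every $z$,
\begin{equation}\label{lower}
|z|\le\theta+L^2\theta^{1-q}F(x,z)\,.
\end{equation}
We combine this with the last line of \eqref{assF}, used with $\theta^q/c$ in place of $\theta$. With $\kappa_1:=q-1+q\kappa$, the result is
\begin{equation}\label{uc}
|z_1-z_2|\le\theta\,[1+F(x,z_1)+F(x,z_2)]+c\,\theta^{-\kappa_1}\DD(x,z_1,z_2)\,.
\end{equation}
In particular $F(x,\cdot)$ is strictly convex.

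For a cube $P$ and a Lipschitz function $g$ on $\bar P$ we define
$$E(P,g):=\min\Big\{\fint_PF(x,Dv)\,dx\ :\ v\in g+W^{1,1}_0(P)\Big\}\,.$$
The minimizer exists and is unique. By truncation it takes values between $\min g$ and $\max g$, so that
\begin{equation}\label{maxp}
|v-g|\le\osc_Pg\qquad\text{in }P\,.
\end{equation}

A periodic integrand is a random medium that does not depend on $\xi$, and we treat the two cases together. We omit the subscript $\xi$ and put $\bar E(P,g):=\EE[E(P,g)]$. Stationarity gives
\begin{equation}\label{stat}
\bar E(P,g(\cdot+k))=\bar E(P+k,g)\qquad\text{for }k\in\Z^n\,.
\end{equation}
(The quantity $E(P,g)$ is a Borel function of $\xi$. It is the increasing limit of the minima obtained by replacing $F$ with its inf-convolution with $j|z|^p$, and each of these is an infimum over a fixed countable set.)

We fix a number $\beta\equiv\beta(\data)\in(0,1/40]$. In the periodic case we take $\beta=1/40$; in the random case it is chosen in Section \ref{secrandom}.

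\begin{definition}\label{defreg}
Let $J\ge1$. A power of two $R\geq 1$ is \emph{$J$-regular} for a realization of the medium if
$$|E(P,g)-\bar E(P,g)|\le R^{-\beta}$$
for every lattice cube $P\subset Q_R$ with side at least $\sqrt R$, and every $g\in C^2(\bar P)$ with $|Dg|\le J$ and $|D^2g|\le R^{5\beta-1}$.
\end{definition}

In a periodic medium every power of two is $J$-regular for every $J$. Until Section \ref{secrandom}, randomness enters only through \eqref{stat} and this definition.

\section{First regularity results}

Here $F$ is any admissible integrand and $u$ is a bounded local minimizer. None of the following standard facts requires a bound on the gap. They apply to $-u$ as well, since $F(x,-z)$ is admissible.

\begin{lemma}[Caccioppoli inequality]\label{cacc}
If $u$ is a local minimizer in $Q_s$, $t<s$ and $k\in\R$, then
$$\int_{Q_t\cap\{u>k\}}F(x,Du)\,dx\le c\int_{Q_s\cap\{u>k\}}\Big[1+\Big(\frac{u-k}{s-t}\Big)^q\Big]dx\,.$$
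In particular, if $\osc_{Q_s}u\le Ks$ with $K\ge1$, then $\fint_{Q_{s/2}}F(x,Du)\,dx\le cK^q$.
\end{lemma}

\begin{proof}
Let $t\le t'<s'<s$. We compare $u$ with $u-\eta(u-k)_+$, where $\eta$ is a cut-off function between $Q_{t'}$ and $Q_{s'}$. By \eqref{basic}, the energy in $Q_{t'}\cap\{u>k\}$ is at most
$$c\int_{(Q_{s'}\setminus Q_{t'})\cap\{u>k\}}\Big[F(x,Du)+1+\Big(\frac{u-k}{s'-t'}\Big)^q\Big]dx\,.$$
We conclude by filling the hole and applying the iteration lemma \cite[Lemma 6.1]{G}.
\end{proof}

\begin{lemma}[De Giorgi lemma]\label{dg}
For every $m\ge1$ there is $\nu\equiv\nu(\data,m)>0$ with the following property. If $u$ is a local minimizer in $Q_r$, $u\le k+mr$, and $|Q_r\cap\{u>k\}|\le\nu r^n$, then $u\le k+r$ in $Q_{r/2}$.
\end{lemma}

\begin{proof}
We may take $r=1$ and $k=0$. Let $k_j:=1-2^{-j}$, $t_j:=1/2+2^{-j-1}$ and $Y_j:=|Q_{t_j}\cap\{u>k_j\}|$. By Lemma \ref{cacc} and \eqref{basic}, the norm of $(u-k_j)_+$ in $W^{1,1}(Q_{t_{j+1}})$ is at most $cm^q2^{qj}Y_j$. Sobolev's inequality gives $2^{-j-1}Y_{j+1}^{1-1/n}\le cm^q2^{qj}Y_j$. Hence $Y_j\to0$ if $Y_0$ is small enough.
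\end{proof}

\begin{lemma}\label{moll}
Assume that $\osc_{Q_t(y)}u\le Kt$ for every $y\in Q_s$. Let $g$ be the convolution of $u$ with a standard mollifier supported in $B_t$. Then
$$|u-g|\le Kt\quad\text{and}\quad|Dg|+t|D^2g|\le c_nK\qquad\text{a.e. in }Q_s\,,$$
where $c_n\geq 1$ depends only on $n$. In particular, $|u(x)-u(y)|\le c_nK|x-y|+2Kt$ for a.e. $x,y\in Q_s$.
\end{lemma}

\begin{proof}
At a Lebesgue point $y$, subtract $u(y)$ from $u$ in the integrals that define $g(y)$, $Dg(y)$ and $D^2g(y)$.
\end{proof}

\section{Halving the step}

The next lemma holds for every admissible integrand. The function $g$ is a Lipschitz approximation of $u$. The functions $u_\pm$ act as substitutes for the translates $u(\cdot\pm e)$, and are not assumed to be minimizers.

\begin{lemma}[Halving]\label{halving}
There is an integer $N\equiv N(\data)$, and for every $K\ge1$ there is $\delta_0\equiv\delta_0(\data,K)\in(0,1/2)$, such that the following holds. Let
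$$0<\delta\le\delta_0\,,\qquad\rho:=\delta^{-N}\,,\qquad\tau:=\rho^{-2n-3}\,,\qquad e\in\{\pm e_1,\dots,\pm e_n\}\,.$$
Let $\mathcal Q$ be a grid of cubes with side at most $\tau$ that is invariant under translation by $e$. Let $u$ be a local minimizer in $Q_{2\rho}$, let $g$ be $K$-Lipschitz in $Q_{2\rho}$, and let $u_\pm\in W^{1,1}(Q_\rho)$. Put $f:=F(\cdot,Du)$ and $f_\pm:=F(\cdot,Du_\pm)$. Assume that
\begin{equation}\label{h1}
|u-g|\le\tau\,,\qquad|u_\pm-g(\cdot\pm e)|\le\tau\qquad\text{in }Q_\rho\,,
\end{equation}
and that, for every $P\in\mathcal Q$ contained in $Q_\rho$,
\begin{equation}\label{h2}
(f)_P\le K\,,\qquad(f_\pm)_P\le(f)_{P\pm e}+\tau\,.
\end{equation}
If $M\ge0$ and
\begin{equation}\label{h3}
g(x+2e)-g(x)\le2M\qquad\text{for all }x\in Q_\rho\,,
\end{equation}
then $g(e)-g(0)\le M+\delta$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $\data$ and $K$, and we decrease $\delta_0$ finitely many times. We fix an integer $N\ge3(\kappa_1+1)$ and set
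$$I:=nN+n+1\,,\qquad\gamma:=\frac{\delta}{4I+2}\,,\qquad w:=g(\cdot+e)-g\,.$$
The function $w$ is $2K$-Lipschitz and $|w|\le K$. For $0\le i\le I$ let
$$s_i:=\frac\rho2-\frac{i\rho}{4I}\,,\qquad A_i:=Q_{s_i}\cap\{w>M+4i\gamma\}\,.$$
We shall prove that
\begin{equation}\label{rec}
|A_{i+1}|\le\delta\big(|A_i|+\delta^{n+1}\big)\qquad\text{for }0\le i<I\,.
\end{equation}
Since $|A_0|\le\delta^{-nN}$, this gives $|A_I|\le2\delta^{n+1}$. If $w(0)>M+\delta$, then $A_I$ contains $B_{\gamma/K}$, and so $|A_I|\ge\delta^n/c$. This is impossible for small $\delta_0$. Hence the lemma follows from \eqref{rec}.

\emph{Step 1: Two competitors.} Fix $i<I$ and put $k:=M+(4i+1)\gamma$. Let $\zeta\in C^{1,1}(\R)$ be determined by $\zeta(k)=0$ and $\zeta'(t)=\min\{(t-k)_+/\gamma,1\}$. Let $\eta\in C_0^\infty(Q_{s_i-1})$ satisfy $0\le\eta\le1$, $\eta=1$ on $Q_{s_{i+1}+1}$ and $|D\eta|\le c/\rho$. We define
$$\psi:=\tfrac12\eta\,\zeta(w)\,,\qquad\vartheta:=\tfrac12\eta\,\zeta'(w)\,.$$
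Both functions vanish outside $A:=Q_{s_i-1}\cap\{w>k\}$. Moreover $0\le\vartheta\le1/2$ and $|D\vartheta|\le c/\delta$. With a tilde denoting evaluation at $x-e$, the competitors are
$$v_+:=u+\psi+\vartheta\,(u_+-u-w)\,,\qquad v_-:=u-\tilde\psi+\tilde\vartheta\,(u_--u+\tilde w)\,.$$
By \eqref{h1}, both expressions in brackets are at most $2\tau$ in absolute value. When we differentiate, the terms $\vartheta Dw$ and $\tilde\vartheta D\tilde w$ cancel, and we find
$$Dv_+=(1-\vartheta)Du+\vartheta Du_++Y_+\,,\qquad Dv_-=(1-\tilde\vartheta)Du+\tilde\vartheta Du_-+Y_-\,,$$
where
$$Y_+=\tfrac12\zeta(w)D\eta+(u_+-u-w)D\vartheta\,,\qquad Y_-=-\tfrac12\zeta(\tilde w)D\tilde\eta+(u_--u+\tilde w)D\tilde\vartheta\,.$$
Thus $|Y_\pm|\le c/\rho\le1$. Also, $Y_+=0$ a.e. outside $A$ and $Y_-=0$ a.e. outside $A+e$.

\emph{Step 2: Energy estimate.} For $0\le t\le1/2$ we have $(1-t)z_1+tz_2=(1-2t)z_1+2t\frac{z_1+z_2}2$, and therefore
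$$F(x,(1-t)z_1+tz_2)\le(1-t)F(x,z_1)+tF(x,z_2)-2t\,\DD(x,z_1,z_2)\,.$$
We test the minimality of $u$ with $v_+$ and with $v_-$, use \eqref{lip}, and add the two inequalities. This gives
$$2\int\vartheta\,\DD(x,Du,Du_+)\,dx\le\mathcal T_1+\mathcal T_2\,,$$
with
\begin{align*}
\mathcal T_1&:=\int\vartheta(f_+-f)\,dx+\int\tilde\vartheta(f_--f)\,dx\,,\\
\mathcal T_2&:=\frac c\rho\int_A(1+f+f_+)\,dx+\frac c\rho\int_{A+e}(1+f+f_-)\,dx\,.
\end{align*}
Every cube of $\mathcal Q$ that meets $A$ lies in $A_i$, because $2K\sqrt n\,\tau<\gamma$. By \eqref{h2},
\begin{equation}\label{cover}
\int_A(1+f+f_+)\,dx+\int_{A+e}(1+f+f_-)\,dx\le c|A_i|\,.
\end{equation}
In $\mathcal T_1$ we replace $\vartheta$ and $\tilde\vartheta$ by their averages on the cubes of $\mathcal Q$. By \eqref{h2} the error is at most $c\rho^n\tau/\delta$. Since $(\tilde\vartheta)_{P+e}=(\vartheta)_P$, what remains is
$$\sum_P(\vartheta)_P|P|\,\big[(f_+)_P-(f)_P+(f_-)_{P+e}-(f)_{P+e}\big]\,.$$
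By the second condition in \eqref{h2}, each square bracket is at most $2\tau$. Altogether,
\begin{equation}\label{energy}
\int\vartheta\,\DD(x,Du,Du_+)\,dx\le\frac c\rho\big(|A_i|+\rho^{n+2}\tau\big)\le\frac c\rho\big(|A_i|+\delta^{n+1}\big)\,.
\end{equation}

\emph{Step 3: The level sets are thin.} Define
$$\Psi:=\min\{(u_+-u-k-3\gamma/2)_+,\gamma\}\,.$$
As $|u_+-u-w|\le2\tau\le\gamma/2$, we have $\Psi=0$ where $w\le k+\gamma$, and $\Psi=\gamma$ where $w\ge k+3\gamma$. Assumption \eqref{h3} says that $w(x)+w(x+e)\le2M$. If $x\in A_{i+1}$, then $w(x)>k+3\gamma>M$, and hence $w(x+e)<M$. So $\Psi(x)-\Psi(x+e)=\gamma$ a.e. in $A_{i+1}$, and
$$\gamma|A_{i+1}|\le\int_{Q_{s_{i+1}+1}}|D\Psi|\,dx\le\int_{Q_{s_{i+1}+1}\cap\{w>k+\gamma\}}|Du_+-Du|\,dx\,.$$
The last domain of integration is contained in $A\cap\{\vartheta=1/2\}$. We apply \eqref{uc} with $\theta=\delta^3$, and then \eqref{cover}--\eqref{energy}:
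$$\gamma|A_{i+1}|\le c\delta^3|A_i|+c\delta^{N-3\kappa_1}\big(|A_i|+\delta^{n+1}\big)\le c\delta^3\big(|A_i|+\delta^{n+1}\big)\,.$$
This implies \eqref{rec} when $\delta_0$ is small.
\end{proof}

We shall use the lemma in rescaled form. For a continuous function $g$ let
$$\Lambda_g(h,s):=\sup\Big\{\frac{(g(x+he)-g(x))_+}h\ :\ x\in Q_s\,,\ e\in\{\pm e_1,\dots,\pm e_n\}\Big\}\,.$$
Suppose that, for every $y\in Q_s$ and every $e$, the rescaled functions $u(y+h\,\cdot)/h$ and $g(y+h\,\cdot)/h$ satisfy the assumptions of Lemma \ref{halving} up to \eqref{h2}, for suitable $u_\pm$ and $\mathcal Q$. Then
\begin{equation}\label{step}
\Lambda_g(h,s-\delta^{-N}h)\le\Lambda_g(2h,s)+\delta\,.
\end{equation}

\section{Autonomous integrands}\label{secauto}

The limit problems in our compactness argument are autonomous, but they may be anisotropic and degenerate. We need the following auxiliary bound for them. For orthotropic integrands with exponents $p_i\ge2$, the Lipschitz continuity of bounded minimizers is due to Bousquet \& Brasco \cite{BB}.

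\begin{prop}\label{auto}
Let $G$ be an admissible integrand that does not depend on $x$, and let $B:=B_{1/2}$ and $m\ge1$. Let $u\in W^{1,1}_{\loc}(Q_1)$ satisfy $0\le u\le m$, $G(Du)\in L^1_{\loc}(Q_1)$, and
\begin{equation}\label{minG}
\int_BG(Du)\,dx\le\int_BG(Dv)\,dx\qquad\text{for all bounded }v\in u+W^{1,1}_0(B)\,.
\end{equation}
Then $\|Du\|_{L^\infty(B_{1/4})}\le c\,m^{q/p}$.
\end{prop}

\begin{proof}
\emph{Step 1: Approximation.} If $G(Dv)\in L^1_{\loc}$ and $v_j$ are mollifications of $v$, then $G(Dv_j)\to G(Dv)$ in $L^1_{\loc}$. This follows from Jensen's inequality and dominated convergence.

Let $u_j$ be mollifications of $u$. Smooth data on a sphere satisfy the bounded slope condition. Hence there is a function $w_j$ that minimizes $\int_BG(Dw)\,dx$ among Lipschitz functions equal to $u_j$ on $\partial B$ \cite[Chapter 1]{G}. By truncation, $0\le w_j\le m$. Mollifying the variations and using \eqref{basic}, we see that $w_j$ is a local minimizer in $B$. A subsequence converges weakly in $W^{1,p}(B)$ to a bounded $w\in u+W^{1,p}_0(B)$, whose energy is at most that of $u$. By \eqref{minG} and strict convexity, $w=u$. It therefore suffices to prove the estimate when $u$ is a Lipschitz local minimizer in $B$.

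\emph{Step 2: Normalization.} Let $d(x):=\dist(x,\partial B)$ and $S:=\esssup_Bd^q\,G(Du)<\infty$. By \eqref{basic} it is enough to show that $S\le cm^q$, and we may assume $S\ge2$. Choose a point of differentiability $x_0$ at which $\lambda:=G(Du(x_0))$ satisfies $d(x_0)^q\lambda>S/2$. Then $\lambda\ge1$, and $G(Du)\le2^{q+1}\lambda$ a.e. in the ball with centre $x_0$ and radius $d(x_0)/2$.

The set $C:=\{z: G(z)\le\lambda,\ G(-z)\le\lambda\}$ is a symmetric convex body, and it contains a ball of radius $\lambda^{1/q}/c$ about the origin. By John's theorem there is a symmetric positive definite matrix $T$ with $T\bar B_1\subset C\subset\sqrt n\,T\bar B_1$. In particular $|T^{-1}|\le c\lambda^{-1/q}$. We define
$$\hat G(z):=\frac{G(Tz)}\lambda\,,\qquad g(x):=\frac{u(x_0+mT^{-1}x)}m\,.$$
For $|z|=1$ we have $Tz\in C$ and $2\sqrt n\,Tz\notin C$, so that $1/c\le\hat G(z)\le1$. The other conditions in \eqref{assF} are invariant under this change of variables. Thus $\hat G$ is admissible, with constants depending only on $\data$.

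The function $g$ is a local minimizer for $\hat G$ in $Q_\varrho$, where $\varrho:=S^{1/q}/(cm)$. There it satisfies $0\le g\le1$ and $\hat G(Dg)\le2^{q+1}$, while $\hat G(Dg(0))=1$. Hence $|Dg|\le c$ and $|Dg(0)|\ge1/c$.

\emph{Step 3: Conclusion.} Suppose that $\varrho$ is large, and let
$$h_j:=2^{-j}\sqrt\varrho\,,\qquad\delta_j:=(h_j/\varrho)^{1/(2N)}\,.$$
Then $\Lambda_g(h_0,\varrho/2)\le\varrho^{-1/2}$ and $\sum_j\delta_j^{-N}h_j\le c\varrho^{3/4}\le\varrho/4$. Since $\hat G$ is autonomous, Lemma \ref{halving} applies at every scale $h_j$, with the minimizer $g$ as its own approximation and its true translates as $u_\pm$. Iterating \eqref{step} gives
$$\Lambda_g(h_j,\varrho/4)\le\varrho^{-1/2}+c\varrho^{-1/(4N)}\qquad\text{for all }j\,.$$
Letting $j\to\infty$ we find $1/c\le|Dg(0)|\le c\varrho^{-1/(4N)}$. Therefore $\varrho\le c$, that is, $S\le cm^q$.
\end{proof}

\section{Blow-up}\label{secblow}

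We now transfer Proposition \ref{auto} to the heterogeneous medium, over a bounded range of scales. It is essential that the constant $K(m)$ below does not depend on $\delta$.

\begin{prop}\label{blow}
There is a function $K(m)=c(\data)\,m^{q/p}$ with the following property. For every $m\ge1$ and $\delta\in(0,1/(8n)]$ there is $J\equiv J(\data,m,\delta)$ such that, if $R\ge J$ is $J$-regular, $Q_r(y)\subset Q_R$ and $r\ge R^{2/3}$, then every local minimizer $u$ in $Q_r(y)$ satisfies
$$\osc_{Q_r(y)}u\le mr\quad\Longrightarrow\quad\osc_{Q_{\delta r}(y)}u\le K(m)\,\delta r\,.$$
\end{prop}

\begin{proof}
The value of $K(m)$ is determined in Step 4. Suppose that the assertion fails for some $m,\delta$ and for every $J=j\in\mathbb N$. We obtain media with the same $\data$, realizations of them, $j$-regular radii $R_j\ge j$, and cubes $Q_{r_j}(y_j)$. After rescaling these cubes to $Q_1$ and adding constants, we have admissible integrands $F_j$ and local minimizers $u_j$ in $Q_1$ with
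\begin{equation}\label{contra}
0\le u_j\le m\,,\qquad\osc_{Q_\delta}u_j>K(m)\,\delta\,.
\end{equation}
By Lemma \ref{cacc}, along a subsequence $u_j\to u$ in $L^q(Q_1)$ and weakly in $W^{1,p}_{\loc}(Q_1)$. We may also assume that the measures $\mu_j:=F_j(x,Du_j)\,dx$ converge locally weakly$^*$ to a Radon measure $\mu$.

\emph{Step 1: The limit integrand.} Let $l_z(x):=z\cdot x$. For an admissible $F$ and a cube $P$, the function $z\mapsto E(P,l_z)$ is convex and admissible, with constants depending only on $\data$. Indeed, the bounds for $|z|=1$ follow from \eqref{lower} and from testing with $l_z$. The symmetry and growth conditions follow by multiplying competitors by scalars. For the last line of \eqref{assF}, let $v_1,v_2$ be the minimizers for $l_{z_1},l_{z_2}$. We integrate that line with $Dv_1,Dv_2$ in place of $z_1,z_2$, and note that $(v_1\pm v_2)/2$ are competitors for $l_{(z_1\pm z_2)/2}$.

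All these properties are preserved by expectations and limits. For $t=2^{-i}$, consider the functions $z\mapsto\bar E((0,\lfloor tr_j\rfloor)^n,l_z)$, computed in the $j$-th medium. They are convex and locally uniformly bounded. Along a diagonal subsequence they converge locally uniformly, as $j\to\infty$, to functions $G_t$. Along a sequence $t\to0$, to which we restrict $t$ from now on, $G_t\to G$ locally uniformly. The integrand $G$ is admissible, with constants depending only on $\data$.

By a \emph{$(j,t)$-cube} we mean the image, under the $j$-th rescaling, of a lattice cube of side $\lfloor tr_j\rfloor$ contained in $Q_{r_j}(y_j)$. Let $E_j$ denote the minimal energy for $F_j$. For large $j$ we have $\lfloor tr_j\rfloor\ge\sqrt{R_j}$. So Definition \ref{defreg} and \eqref{stat} give, for fixed $t$ and $z$,
\begin{equation}\label{cell}
E_j(P,l_z)\to G_t(z)\qquad\text{uniformly over $(j,t)$-cubes }P\,.
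\end{equation}

\emph{Step 2: Lower bound.} We show that $\mu\ge G(Du)\,dx$, by the blow-up method of \cite{FM}. Let $x_0$ be a point where $u$ is differentiable in the $L^1$-sense and $\mu$ has a finite density $\mu'(x_0)$ with respect to cubes. Almost every point is of this kind. Let $l$ be the affine tangent function at $x_0$ and $z:=Du(x_0)$. In this step constants also depend on $z$.

Let $P:=Q_{t/2}(x_0)$ and $P':=Q_{\lambda t/2}(x_0)$, with $\lambda\in(0,1)$. Choose $(j,t)$-cubes $P_j$ whose vertices converge to those of $P$. Let $\hat u_j$ be the truncation of $u_j$ at the levels $\inf_Pl$ and $\sup_Pl$. Then, in $P$,
$$|\hat u_j-l|\le\min\{|u_j-l|,ct\}\,,\qquad F_j(x,D\hat u_j)\le F_j(x,Du_j)\,.$$
Let $\eta\in C^\infty_0(P)$ be a cut-off function that equals $1$ on $P'$, with $|D\eta|\le c/((1-\lambda)t)$. For large $j$, the function $l+\eta(\hat u_j-l)$ is a competitor for $E_j(P_j,l)$. Hence, by \eqref{basic},
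$$|P_j|E_j(P_j,l_z)\le\mu_j(P)+c\mu_j(P\setminus P')+c|P_j\setminus P'|+\frac c{(1-\lambda)^q}\int_P\frac{|u_j-l|}t\,dx\,.$$
We let $j\to\infty$, use \eqref{cell}, divide by $t^n$ and let $t\to0$. The result is
$$G(z)\le\mu'(x_0)+c(1-\lambda^n)(\mu'(x_0)+1)\,.$$
The claim follows as $\lambda\to1$. In particular $G(Du)\in L^1_{\loc}(Q_1)$.

\emph{Step 3: Minimality of the limit.} We prove \eqref{minG}. Let $\phi$ be continuous on $\bar Q_1$ and affine on each of finitely many simplices. Take a grid of $(j,t)$-cubes. On each cube $P$ of the grid that lies in one simplex, replace $\phi$ by the minimizer for $E_j(P,\phi)$, and call the resulting function $\phi_j$. By \eqref{maxp} and \eqref{cell}, for every ball or spherical shell $U\Subset Q_1$,
$$|\phi_j-\phi|\le c_\phi t\,,\qquad\limsup_{j\to\infty}\int_UF_j(x,D\phi_j)\,dx\le\int_UG_t(D\phi)\,dx+c_\phi t\,.$$
Let $s\in(0,1/8)$ and $U:=B_{1/2+2s}\setminus\bar B_{1/2+s}$. Let $\eta$ be a cut-off function between these two balls. We compare $u_j$ with $\eta\phi_j+(1-\eta)u_j$, and let first $j\to\infty$ and then $t\to0$. Using Step 2 on the left-hand side, we obtain
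\begin{align*}
\int_BG(Du)\,dx&\le\int_{B_{1/2+s}}G(D\phi)\,dx\\
&\quad+c\mu(\bar U)+c\int_U\Big[1+G(D\phi)+\frac{|\phi-u|^q}{s^q}\Big]dx\,.
\end{align*}
Now let $v$ be as in \eqref{minG}, with finite energy, and extend it by $u$ outside $B$. By mollification and affine interpolation, we can let $\phi\to v$ in $L^q(B_{3/4})$ with $G(D\phi)\to G(Dv)$ in $L^1(B_{3/4})$. The term containing $s^{-q}$ disappears, since $v=u$ in $U$. Finally we let $s\to0$. Then $\mu(\bar U)\to0$, and \eqref{minG} follows.

\emph{Step 4: Contradiction.} By Proposition \ref{auto}, $|u-u(0)|\le c_1m^{q/p}\delta$ in $Q_{2\delta}\subset B_{1/4}$, with $c_1\equiv c_1(\data)$. Let $k:=u(0)+(c_1m^{q/p}+1)\delta$. Then $|Q_{2\delta}\cap\{u_j>k\}|\to0$ and $u_j\le k+m$. For large $j$, Lemma \ref{dg} gives $u_j\le k+2\delta$ in $Q_\delta$. The same argument applies to $-u_j$. This contradicts \eqref{contra} if we choose $K(m):=(2c_1+6)m^{q/p}$.
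\end{proof}

\section{Propagation of slopes}\label{secprop}

Repeated use of Proposition \ref{blow} alone would replace $m$ by $K(m)$, then by $K(K(m))$, and so on. In this section we remove this growth. For $\omega>0$ we define the \emph{slope of $u$ in $Q_R$ with tolerance $\omega$} as
$$[u]_{\omega,R}:=\inf\big\{M\ge0:\ |u(x)-u(y)|\le M|x-y|_1+\omega R\ \text{ for a.e. }x,y\in Q_R\big\}\,.$$
It is non-increasing in $\omega$. The first lemma shows that an arbitrary bound at a fine scale $t$ can be improved to an almost exact one at scales $h\gg t$.

\begin{lemma}[Sharpening]\label{sharp}
There is $\chi\equiv\chi(\data)\in(0,1)$, and for every $K\ge1$ there are $\omega_1\in(0,1)$ and $c_*\ge1$ depending on $\data$ and $K$, such that the following holds. Let $R$ be $c_*$-regular and let
$$R^{-\beta}\le\omega\le\omega_1\,,\qquad\omega^4R\le t\le\omega_1h\,,\qquad h\le\omega R\,,\qquad R/2\le s\le3R/4\,.$$
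Let $u$ be a local minimizer in $Q_R$ with
\begin{equation}\label{fine}
\osc_{Q_t(y)}u\le Kt\qquad\text{for all }y\in Q_s\,.
\end{equation}
Then, for a.e. $x,y\in Q_{s-\omega^{1/5}R}$,
\begin{equation}\label{sharpest}
|u(x)-u(y)|\le\big([u]_{\omega,R}+c_*(t/h)^\chi+\omega^{\chi/5}\big)|x-y|_1+c_*h\,.
\end{equation}
\end{lemma}

\begin{proof}
Constants depend on $\data$ and $K$. We take $\omega_1$ small and $c_*$ large in terms of them, and set $\chi:=1/(4N(2n+3))$.

\emph{Step 1: Choice of the scales.} Let $g$ be given by Lemma \ref{moll}. In $Q_s$ it satisfies
$$|Dg|\le c_nK\le c_*\,,\qquad|D^2g|\le c_nK/t\le\omega^{-5}/R\le R^{5\beta-1}\,.$$
So $g$ and its translates can be used in Definition \ref{defreg}. Let $H_0$ be the largest power of two not exceeding $\sqrt\omega R$, and let $H_1$ be the power of two in $[h,2h)$. Put $s_0:=s-\omega^{1/5}R/2$. Since increments of $g$ are averages of increments of $u$,
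\begin{equation}\label{top}
\Lambda_g(H_0,s_0)\le[u]_{\omega,R}+2\sqrt\omega\,.
\end{equation}
For each power of two $H\in[H_1,H_0/2]$ we set
$$\delta\equiv\delta(H):=\max\{t/H,\omega^{1/4}\}^\chi\,.$$
The corresponding parameters $\rho$ and $\tau$ of Lemma \ref{halving} satisfy
\begin{equation}\label{param}
\tau^4=\max\{t/H,\omega^{1/4}\}\,,\qquad\rho H\le\omega^{-1/4}H\le\omega^{1/4}R\,.
\end{equation}
In particular, $\delta$ and $\tau$ are as small as we wish, and $Q_{2\rho H}(y)\Subset Q_s$ for $y\in Q_{s_0}$. Let $\ell$ be the power of two in $(\tau^2H/2,\tau^2H]$. Then $\ell$ divides $H$, $t/\ell\le2\tau^2$, and $\ell\ge t\ge R^{1-4\beta}\ge\sqrt R$.

\emph{Step 2: Substitutes for the translates.} Fix $y\in Q_{s_0}$ and $e\in\{\pm e_i\}$. We consider the cubes $P$ of the grid with vertices in $\ell\Z^n$ that are contained in $Q_{2\rho H}(y)$. Let $f:=F(\cdot,Du)$. By \eqref{fine} and Lemma \ref{cacc}, the integral of $f$ over $Q_{t/2}(x)$ is at most $ct^n$ for every $x\in Q_s$. By covering,
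$$(f)_P\le c\,,\qquad\int_{P\cap\{\dist(\cdot,\partial P)<t\}}(1+f)\,dx\le ct\ell^{n-1}\,.$$
We use $g+\min\{1,\dist(\cdot,\partial P)/t\}(u-g)$ as a competitor in $P$. As $|u-g|\le Kt$, it follows from \eqref{basic} that
\begin{equation}\label{glue}
E(P,g)\le(f)_P+ct/\ell\le(f)_P+c\tau^2\,.
\end{equation}
On each cube $P$ that meets $Q_{\rho H}(y)$, let $u_\pm$ be the minimizer for $E(P,g(\cdot\pm He))$. These pieces have matching traces, so they define functions $u_\pm\in W^{1,1}(Q_{\rho H}(y))$. By \eqref{maxp} and \eqref{param},
$$|u_\pm-g(\cdot\pm He)|\le c\ell\le\tau H\,,\qquad|u-g|\le Kt\le\tau H\,.$$
Using the regularity of $R$ twice, together with \eqref{stat} and \eqref{glue}, we get
\begin{align*}
\fint_PF(x,Du_\pm)\,dx&=E(P,g(\cdot\pm He))\le E(P\pm He,g)+2R^{-\beta}\\
&\le(f)_{P\pm He}+c\tau^2+2\omega\le(f)_{P\pm He}+\tau\,.
\end{align*}
After rescaling by $H$, these are the assumptions \eqref{h1}--\eqref{h2}, with a constant $c$ in place of $K$. Hence \eqref{step} holds with step $H$ and error $\delta(H)$, for all radii up to $s_0$.

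\emph{Step 3: Summation.} There are at most $c|\log\omega|$ values of $H$. Therefore
$$\sum_H\delta(H)\le c(t/h)^\chi+c|\log\omega|\,\omega^{\chi/4}\,,\qquad\sum_H\delta(H)^{-N}H\le\omega^{1/4}R\le\frac{\omega^{1/5}R}2\,.$$
Starting from \eqref{top} and iterating \eqref{step}, we arrive at
$$\Lambda:=\Lambda_g(H_1,s-\omega^{1/5}R)\le[u]_{\omega,R}+c(t/h)^\chi+\omega^{\chi/5}\,.$$
Let $x,y\in Q_{s-\omega^{1/5}R}$. By at most $|x-y|_1/H_1$ steps of the form $\pm H_1e_i$ we can move from $x$ to a point within distance $\sqrt nH_1$ of $y$, without leaving that cube. Thus $g(y)-g(x)\le\Lambda|x-y|_1+ch$. Exchanging $x$ and $y$, and recalling that $|u-g|\le Kt$, we obtain \eqref{sharpest}.
\end{proof}

We can now dispense with the fine-scale assumption \eqref{fine}.

\begin{prop}[Almost monotonicity of the slope]\label{mono}
For every $M\ge1$ there are $\omega_0\in(0,1)$ and $J\ge1$, depending on $\data$ and $M$, such that the following holds. Let $R\ge J$ be $J$-regular, let $R^{-\beta}\le\omega\le\omega_0$, and let $u$ be a local minimizer in $Q_R$ with $[u]_{\omega,R}\le M$. Then
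\begin{equation}\label{monoest}
[u]_{\omega/2,R/2}\le[u]_{\omega,R}+\omega^{\chi/6}\,.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Choice of the constants.} Let $m:=2n(M+2)+1$, and let $K:=K(m)$ be as in Proposition \ref{blow}. Let $\omega_1$ and $c_*$ be the constants of Lemma \ref{sharp} for this $K$. Next choose $\delta\in(0,1/(8n)]$ so that
\begin{equation}\label{delta}
\sqrt\delta\le\omega_1\,,\qquad c_*\delta^{\chi/2}\le1\,,\qquad c_*\sqrt\delta\le1/2\,.
\end{equation}
Let $J\ge c_*$ be as in Proposition \ref{blow} for these $m$ and $\delta$. Finally, we take $\omega_0\le\delta$ sufficiently small.

\emph{Step 2: Induction.} Put $r_j:=2^{-j}\omega R$ and $s_j:=3R/4-2j\omega^{1/5}R$. Let $j_*$ be the last index with $r_{j_*}\ge\omega^3R$. Then $j_*\le c|\log\omega|$, so that $s_{j_*+1}\ge R/2$ for small $\omega_0$. We claim that, for $0\le j\le j_*$,
\begin{equation}\label{ind}
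\osc_{Q_{r_j}(y)}u\le mr_j\qquad\text{for all }y\in Q_{s_j}\,.
\end{equation}
For $j=0$ this follows from $[u]_{\omega,R}\le M$. Assume \eqref{ind} for some $j\le j_*$. Since $r_j\ge R^{1-3\beta}\ge R^{2/3}$, Proposition \ref{blow} gives
\begin{equation}\label{look}
\osc_{Q_{\delta r_j}(y)}u\le K\delta r_j\qquad\text{for all }y\in Q_{s_j}\,.
\end{equation}
We apply Lemma \ref{sharp} with $s=s_j$, $t=\delta r_j\ge\omega^4R$ and $h=\sqrt\delta\,r_j$. In view of \eqref{delta},
$$|u(x)-u(y)|\le(M+2)|x-y|_1+r_{j+1}\qquad\text{for a.e. }x,y\in Q_{s_j-\omega^{1/5}R}\,.$$
By the choice of $m$, this implies \eqref{ind} for $j+1$.

\emph{Step 3: Conclusion.} In particular \eqref{look} holds for $j=j_*$. We apply Lemma \ref{sharp} once more, with $s=s_{j_*}$, $t=\delta r_{j_*}$ and $h=\omega^2R$, so that $t/h\le\omega$. For small $\omega_0$ we have
$$c_*h\le\frac\omega2\cdot\frac R2\,,\qquad c_*\omega^\chi+\omega^{\chi/5}\le\omega^{\chi/6}\,,$$
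and \eqref{monoest} follows from \eqref{sharpest}.
\end{proof}

\section{Iteration and Theorems \ref{main1}--\ref{main2}}

The following statement contains the deterministic part of all our results. It holds for arbitrary $1<p\le q<\infty$.

\begin{prop}\label{det}
For every $m\ge1$ there is $J\equiv J(\data,m)$ with the following property. Let $X\ge J$, and assume that every power of two not smaller than $X$ is $J$-regular. If $u$ is a local minimizer in $Q_R$ and $\osc_{Q_R}u\le mR$, then
$$\osc_{Q_r}u\le c(\data)\,m^{q/p}\,r\qquad\text{whenever }X\le r\le R\,.$$
\end{prop}

\begin{proof}
Let $K:=K(4m)$ and $M:=c_nK+1$, and let $\omega_0$ be given by Proposition \ref{mono}. We may decrease $\omega_0$ so that $\sum_{k\geq 0}(2^{-k}\omega_0)^{\chi/6}\le1/2$. Let $\delta:=\min\{\omega_0/(2K),1/(8n)\}$. We choose $J\geq 4$ so large that Proposition \ref{mono} applies for $M$, that Proposition \ref{blow} applies for $4m$ and $\delta$, and that
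$$J^{-\beta}\le\omega_0\,,\qquad\sum_{k\geq 0}(2^kJ)^{-\beta\chi/6}\le1/2\,.$$

We may assume that $r\le R/4$. Let $2R_0$ be the largest power of two not exceeding $R$. Then $R_0\ge r$ and $\osc_{Q_{2R_0}}u\le4mR_0$. We apply Proposition \ref{blow} in the cubes $Q_{R_0}(y)\subset Q_{2R_0}$, $y\in Q_{R_0}$, and then Lemma \ref{moll}. This gives $[u]_{\omega_0,R_0}\le M-1$.

For those $k\ge0$ for which $R_k:=2^{-k}R_0\ge r$, we define
$$\omega^{(k)}:=\max\{2^{-k}\omega_0,R_k^{-\beta}\}\,.$$
Then $R_k^{-\beta}\le\omega^{(k)}\le\omega_0=\omega^{(0)}$ and $\omega^{(k+1)}\ge\omega^{(k)}/2$. Moreover $\sum_k(\omega^{(k)})^{\chi/6}\le1$. By induction, Proposition \ref{mono} yields
$$[u]_{\omega^{(k)},R_k}\le M-1+\sum_{i<k}(\omega^{(i)})^{\chi/6}\le M\,.$$
Hence $\osc_{Q_{R_k}}u\le(2nM+1)R_k$. We conclude by choosing $k$ with $r\le R_k<2r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
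Every power of two is regular, so Proposition \ref{det} applies with $X=J$. If $1\le r<J$, we bound $\osc_{Q_r}u$ by the oscillation in $Q_{\min\{J,R\}}$, which is at most $cm^{q/p}J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $m\ge1$. For $y\in Q_{1/2}$, let $U:=u(y+\eps\,\cdot)/\eps$ and $R:=1/(2\eps)$. Then $U$ is a local minimizer in $Q_R$ for a translate of the periodic integrand $b(x)(|z|^p+a(x)|z|^q)$, and $\osc_{Q_R}U\le2mR$. Theorem \ref{main2} gives $\osc_{Q_1}U\le c$, that is, $\osc_{Q_\eps(y)}u\le c\eps$. Estimate \eqref{est1} now follows from Lemma \ref{moll}.

After subtracting a constant we have $|U|\le c$ in $Q_1$, and by Lemma \ref{cacc} the energy of $U$ in $Q_{1/2}$ is at most $c$. Under \eqref{gap}, $DU$ is locally H\"older continuous by \cite[Theorem 1.1]{BCM}. The estimates in the proof of that theorem \cite[Sections 9--10]{BCM} bound $\|DU\|_{L^\infty(Q_{1/4})}$ in terms of $n,p,q,L,\alpha$, $[a]_{0,\alpha}$, $[b]_{0,\alpha}$, and the supremum and energy of $U$ in $Q_{1/2}$. Since $DU=Du(y+\eps\,\cdot)$, this proves \eqref{est2}.
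\end{proof}

\section{Concentration and Theorem \ref{main3}}\label{secrandom}

It remains to show that large radii are regular with high probability. As in \cite{GNO,CG}, we estimate the effect of a local change of the medium. Unlike there, we do not linearize the equation.

We use the following consequence of \cite[Theorems 6.7 and 6.9]{BLM}. Let $Z$ be a bounded function of finitely many independent variables. Let $Z+\Delta_k$ be its supremum with respect to the $k$-th variable, the others being fixed. If $\Delta_k\le d$ and $\sum_k\Delta_k^2\le V$ for constants $d$ and $V$, then
\begin{equation}\label{blm}
\PP(|Z-\EE Z|>t)\le2\exp\Big(-\frac{t^2}{4(V+dt)}\Big)\qquad\text{for }t>0\,.
\end{equation}

\begin{lemma}\label{conc}
Assume \eqref{range}. There is $\sigma\equiv\sigma(\data)\in(0,1]$ such that
$$\PP\big(|E(P,g)-\bar E(P,g)|>t\big)\le2\exp\big(-t^2\ell^\sigma/c(\data,J)\big)$$
for every lattice cube $P$ of side $\ell$, every $J$-Lipschitz function $g$ and every $t\in(0,1]$.
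\end{lemma}

\begin{proof}
Constants depend on $\data$ and $J$, unless stated otherwise. Let $Z:=\ell^nE(P,g)$, and let $v$ be the corresponding minimizer. Put $\varphi:=v-g$, extended by zero outside $P$. By \eqref{maxp}, $|\varphi|\le c\ell$. For $k\in\Z^n$ we define
$$\mathcal E_k:=\int_{P\cap Q_2(k)}[1+F(x,Dv)]\,dx\,,\qquad\text{so that}\qquad\sum_k\mathcal E_k\le c\ell^n\,.$$

\emph{Step 1: The influence of one variable.} Let $\varphi_k:=(\varphi)_{Q_2(k)}$ if $Q_2(k)\subset P$, and $\varphi_k:=0$ otherwise. In the second case $\varphi$ vanishes on a unit cube contained in $Q_2(k)$. In both cases Poincar\'e's inequality gives
$$\int_{Q_2(k)}|\varphi-\varphi_k|^p\,dx\le c\,\mathcal E_k\,.$$
Let $\eta$ be a cut-off function between $Q_1(k)$ and $Q_2(k)$. The function $v-\eta(\varphi-\varphi_k)$ has the same boundary values as $v$, and its gradient equals $Dg$ in $P\cap Q_1(k)$. Changing $\xi_k$ affects the integrand only in $Q_1(k)$. We use this function as a competitor in the modified medium and obtain, by \eqref{basic},
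\begin{equation}\label{infl}
\Delta_k\le c\,\mathcal E_k+c\int_{Q_2(k)}|\varphi-\varphi_k|^q\,dx\le c\min\{\ell^{q-p}\mathcal E_k,\ \mathcal E_k+\ell^q\}\,.
\end{equation}
We claim that
\begin{equation}\label{claim}
\Delta_k\le c\ell^{n-\sigma}\,,\qquad\sum_k\Delta_k^2\le c\ell^{2n-\sigma}\,.
\end{equation}
By \eqref{blm}, this implies the lemma.

\emph{Step 2: The case $q<(n+p)/2$.} We repeat the proof of Lemma \ref{cacc} with the competitors $v-\eta\varphi$, where $\eta$ is a cut-off function between cubes lying between $Q_2(k)$ and $Q_3(k)$. This gives $\mathcal E_k\le c\ell^q$. By \eqref{infl}, $\Delta_k\le c\ell^q$ and
$$\sum_k\Delta_k^2\le c\ell^q\,\ell^{q-p}\sum_k\mathcal E_k\le c\ell^{n+2q-p}\,.$$
So \eqref{claim} holds with $\sigma:=\min\{1,n+p-2q\}$.

\emph{Step 3: The case $q=p$.} Fix $k$, and for $s\ge1$ let
$$\Phi(s):=\int_{Q_s(k)}(J^p+|D\varphi|^p)\,dx\,,\qquad U:=Q_{4s}(k)\setminus\bar Q_s(k)\,.$$
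Let $\bar\varphi:=(\varphi)_U$ if $Q_{2s}(k)\subset P$, and $\bar\varphi:=0$ otherwise. In the second case $\varphi$ vanishes on a fixed fraction of $U$. We compare $v$ with $v-\eta(\varphi-\bar\varphi)$, where $\eta$ is a cut-off function between $Q_s(k)$ and $Q_{2s}(k)$. Poincar\'e's inequality on the connected set $U$ gives
$$\Phi(s)\le c(\data)\,[\Phi(4s)-\Phi(s)]\,.$$
Filling the hole, we find $\Phi(s)\le4^{-\sigma}\Phi(4s)$ for some $\sigma\equiv\sigma(\data)\in(0,1]$. Iteration yields
$$\mathcal E_k\le c\,\Phi(2)\le c\ell^{-\sigma}\Phi(2\ell)\le c\ell^{n-\sigma}\,.$$
Since $\Delta_k\le c\,\mathcal E_k$ by \eqref{infl}, the claim \eqref{claim} follows in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We take $\beta:=\sigma/(20n)$, and let $J$ be given by Proposition \ref{det}. Constants depend on $\data$ and $m$.

Fix a large power of two $R$ and a cube $P$ as in Definition \ref{defreg}. Let $\mathcal G$ be the class of functions $g$ allowed there. We divide $P$ into at most $cR^{7n\beta}$ cubes with side at most $R^{1-7\beta}$. On each of them, the gradient of any $g\in\mathcal G$ oscillates by at most $cR^{-2\beta}$. We record the values of $Dg$ at their centres with accuracy $R^{-2\beta}$, and select one member of $\mathcal G$ for each record that occurs. This gives a deterministic family $\mathcal G'\subset\mathcal G$ with
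$$\#\mathcal G'\le\exp(cR^{7n\beta}\log R)\le\exp(cR^{8n\beta})\,.$$
For every $g\in\mathcal G$ there is $g'\in\mathcal G'$ with $\|Dg-Dg'\|_{L^\infty(P)}\le cR^{-2\beta}$. Adding $\pm(g-g')$ to the minimizers and using \eqref{lip}, we see that
$$|E(P,g)-E(P,g')|\le cR^{-2\beta}\le R^{-\beta}/4\,.$$
The same bound then holds for $\bar E$.

Thus $R$ is $J$-regular as soon as $|E(P,g')-\bar E(P,g')|\le R^{-\beta}/2$ for all $P$ and all $g'\in\mathcal G'$. There are at most $cR^{n+1}$ cubes $P$, and their sides are at least $\sqrt R$. Since $\sigma/2-2\beta\ge9n\beta$, Lemma \ref{conc} gives
$$\PP(R\text{ is not $J$-regular})\le cR^{n+1}\exp\big(cR^{8n\beta}-R^{9n\beta}/c\big)\le c\exp(-R^{2\beta})\,.$$
Let $X_m$ be the smallest power of two $X\ge J$ such that all powers of two $R\ge X$ are $J$-regular. Summing the last estimate over dyadic radii gives \eqref{tail}, and \eqref{est3} is Proposition \ref{det}.
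\end{proof}

\begin{proof}[Proof of Corollary \ref{main4}]
We may assume that $r\le R/4$. By homogeneity, we may also assume that $\fint_{Q_R}|Du|^p\,dx=1$. The local boundedness estimate for minimizers with standard growth \cite[Chapter 7]{G} and Poincar\'e's inequality give $\osc_{Q_{R/2}}u\le m_0R/2$, with $m_0\equiv m_0(\data)\geq 1$. We apply Theorem \ref{main2}, or Theorem \ref{main3} with $X:=X_{m_0}$, and obtain $\osc_{Q_{2r}}u\le cr$. Lemma \ref{cacc} now yields $\fint_{Q_r}|Du|^p\,dx\le c$.
\end{proof}

\end{document}
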